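# Non-orderability of the contact boundaries of flexible Weinstein domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary of every flexible Weinstein domain of dimension at least six carries a contractible positive loop of contactomorphisms, as predicted by Hedicke and Shelukhin. The loop is obtained from a splitting of the manifold into an attractor, a repeller and a wandering set.

## 1. Introduction and formulation of the result

In 2000 Y. Eliashberg and L. Polterovich [EP] proposed to compare contact isotopies by means of *positive* paths, which move every point transversely to the contact hyperplanes in the direction of the coorientation. They showed that the resulting relation is a partial order unless the following happens.

**Definition 1.1.** A closed cooriented contact manifold is *non-orderable* if it admits a contractible positive loop of contactomorphisms.

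Many contact manifolds are orderable, among them the real projective spaces [EP], the lens spaces [Sa], the unit cotangent bundles [CN] and the boundaries of Liouville domains with non-zero symplectic homology [CCD].

The first non-orderable examples were found in 2006 by Y. Eliashberg, S. Kim and L. Polterovich [EKP]. They are the ideal boundaries of $V\times\mathbb C^2$, where $V$ is a Liouville manifold. In 2024 J. Hedicke and E. Shelukhin [HS] obtained the boundaries of all subcritical Weinstein domains of dimension at least six, the standard $S^1\times S^2$, and the open books whose page has a subcritical or a smooth loose skeleton. Recently J. Hedicke [He] added an overtwisted structure on $S^3$.

Recall that a Weinstein domain of dimension $2n+2$ is built from handles of index at most $n+1$. It is *subcritical* if the index $n+1$ does not occur.

**Definition 1.2.** A Weinstein domain of dimension $2n+2\ge 6$ is *flexible* if, up to Weinstein homotopy, it is obtained from a subcritical one by attaching handles of index $n+1$ along a loose Legendrian link.

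Looseness is recalled in Section 3. This definition agrees with that of [CE], by the existence and uniqueness theorems of Chapters 13 and 14 there. In [HS, Section 1.2] it is stated as an open expectation that the boundaries of flexible domains are non-orderable. We prove this.

**Theorem 1.** *The boundary of any flexible Weinstein domain of dimension at least six is non-orderable.*

There is no restriction on the topology of the domain $W$. If $H_{n+1}(W)\neq0$, then $\partial W$ has no subcritical filling [BGZ].

Every Weinstein domain of dimension at least six has a flexible structure in the same almost symplectic class [CE]. Hence every Weinstein fillable contact structure in dimension at least five is homotopic, as an almost contact structure, to one which is Weinstein fillable and non-orderable. This applies, for instance, to unit cotangent bundles.

The three-dimensional analogue is false: Legendrian surgery on a once stabilized unknot in $S^3$ gives a standard lens space, which is orderable.

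Theorem 1 follows from a more general statement. The skeleton of a Weinstein page of a supporting open book in $Y_0^{2n+1}$ is an *isotropic complex*. This means that it has a filtration by compact sets $L^0\subset\dots\subset L^n=L$ in which $L^i\smallsetminus L^{i-1}$ is an isotropic $i$-manifold with finitely many components, called *cells*. Following [CM], the skeleton is *loose* if each $n$-cell is loose in the complement of the rest of $L$.

**Theorem 2.** *Let $Y_0$ be a closed connected contact manifold of dimension at least five, supported by an open book whose Weinstein page has a loose skeleton. Let $Y$ be obtained from $Y_0$ by Legendrian surgery along a loose link of spheres, possibly empty. Then $Y$ is non-orderable.*

The proof uses a splitting like the one in the classification of Morse–Smale diffeomorphisms by Ch. Bonatti, V. Grines, F. Laudenbach and O. Pochinka [BGLP]. There the manifold is split into an attractor, a repeller and a wandering set, and a global map is assembled by treating the invariant manifolds of the saddles one after another.

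Here we construct a repeller $R\subset Y$ and, going through its strata in order, a contractible loop which is positive on $R$. We then show that every compact set in the basin $Y\smallsetminus R$ of the dual attractor has arbitrarily many disjoint contact images. These two facts force non-orderability. The disjoint images come from a source-sink contact flow on $Y_0$, and the main work is to carry them through the surgery.

Contact flows of this kind were used by S. Courte and P. Massot [CM] and in [HS]. Loops which are positive only on a subset were studied by I. Uljarević [Ul], whose terminology we adopt.

The paper is arranged as follows.

- In Section 2 we prove a dynamical criterion of non-orderability and construct loops which are positive on subsets.
- In Section 3 we show that removing a loose Legendrian does not obstruct the displacement of handlebodies. This is the key point.
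- In Section 4 we construct the repeller and prove Theorems 1 and 2.
- Section 5 contains two topological statements used in Section 3.

## 2. Dynamics of contact isotopies

Throughout, $(M,\xi=\ker\alpha)$ is a cooriented contact manifold without boundary, of dimension $2n+1\ge5$.

Let $G(M)$ be the group of compactly supported contact isotopies starting at the identity, taken up to homotopy with fixed ends. An element acts on $M$ through its end. It is *supported* in a set if some representative is. Elements with disjoint supports commute.

For an isotopy $a_t$ we put
$$h^a_t(p)=\alpha(\partial_ta_t(p)),\qquad H^a_t=h^a_t\circ a_t^{-1},\qquad a_t^*\alpha=c^a_t\,\alpha .$$
Thus $H^a_t$ is the contact Hamiltonian and $c^a_t>0$ is the conformal factor. The chain rule gives
$$h^{ab}_t=h^a_t\circ b_t+(c^a_t\circ b_t)\,h^b_t, \tag{1}$$
and consequently
$$h^{a^{-1}b}_t(p)>0\iff H^b_t>H^a_t\ \text{ at the point } b_t(p). \tag{2}$$
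The isotopy is *positive on* $Z$ if $h^a_t>0$ on $Z$ for all $t$.

**Definition 2.1.** A compact set $Z\subset M$ is *immaterial in $M$* if some contractible loop of compactly supported contactomorphisms of $M$ is positive on $Z$.

This property is preserved by contactomorphisms and by enlarging $M$. It passes to a sufficiently small compact neighborhood of $Z$.

**Definition 2.2.** A compact set $K\subset M$ is *$m$-displaceable in $M$* if it has $m$ pairwise disjoint images under elements of $G(M)$. It is *infinitely displaceable* if this holds for every $m$.

For $x,y\in G(M)$ we write $x\prec_Zy$ if a path in $G(M)$ from $x$ to $y$ is positive on $Z$. Corners of positive paths can be smoothed, so this relation is transitive. It is invariant under left multiplication, and $Z$ is immaterial exactly when $1\prec_Z1$.

Our local model is the contact flow on $S^{2n+1}\subset\mathbb C\times\mathbb C^n$ given by
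$$\mathcal E^t(z_0,z')=\frac{(z_0\cosh t+\sinh t,\ z')}{z_0\sinh t+\cosh t}.$$
It has a hyperbolic source $\infty=(-1,0)$ and a hyperbolic sink $(1,0)$, and $\operatorname{Re}z_0$ increases along all other orbits. It preserves the Legendrian *real sphere* $S^{2n+1}\cap\mathbb R^{n+1}$.

A *ball* in $M$ is the image of a cap $\{\operatorname{Re}z_0\ge c\}$, $|c|<1$, under a contact embedding of a neighborhood of that cap. It is *adapted* to a Legendrian $\Lambda$ if $\Lambda$ corresponds to the real sphere. Every point of $\Lambda$ has arbitrarily small adapted balls.

By cutting off $\mathcal E^t$, we can carry any compact subset of the interior of a ball arbitrarily close to its centre, with arbitrarily small conformal factor. The isotopy is supported in the interior of the ball.

**Proposition 2.3.** *Let $Y$ be closed and let $R\subset Y$ be immaterial. If every compact subset of $Y\smallsetminus R$ is infinitely displaceable in $Y$, then $Y$ is non-orderable.*

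The proof combines fragmentation with contraction of balls, as in [FPR], and uses commuting displaced copies, as in [BIP].

**Proof.** Write $\prec$ for $\prec_Y$. This relation is invariant under multiplication on both sides.

Let $\mu$ be a contractible loop which is positive on an open neighborhood $N$ of $R$. Choose a compact set $K\subset Y\smallsetminus R$ and a Hamiltonian $F\ge0$ which is supported in $\operatorname{int}K$ and positive on $Y\smallsetminus N$. Let $\varphi^t$ be its flow. By (1), the path $\mu_t\varphi^{kt}$ is positive on $Y$ for large $k$. Hence $g=\varphi^k$ is supported in $\operatorname{int}K$ and satisfies $1\prec g$.

Let $\kappa>0$ be a lower bound for the Hamiltonian of a positive representative of $g$. Concatenation gives a representative of $g^l$ with Hamiltonian at least $l\kappa$. By (2):

- (i) for every $z\in G(Y)$ we have $z\prec g^l$ when $l$ is large;
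- (ii) if $z$ is generated by a Hamiltonian smaller than $\kappa$, then $z\prec g$.

By the contact fragmentation lemma [Ba], $g=x_1\cdots x_r$, where each $x_j$ is supported in the interior of a ball contained in $K$. Put $m=r+1$. Choose $b_1,\dots,b_m\in G(Y)$ such that $K,b_1K,\dots,b_mK$ are pairwise disjoint, and set
$$g_i=b_igb_i^{-1},\qquad y_j=\prod_{i=1}^m b_ix_jb_i^{-1}.$$
Then $g_1\cdots g_m=y_1\cdots y_r$.

The element $y_j$ is supported in $m$ disjoint balls which avoid $K$. Contracting inside these balls, we obtain an element $s$, supported off $K$, such that $sy_js^{-1}$ has Hamiltonian smaller than $\kappa$. Since $s$ commutes with $g$, (ii) gives $y_j\prec g$. The $g_i$ commute, so for every $k\geq 1$
$$g_1^k\cdots g_m^k=(y_1\cdots y_r)^k\prec g^{rk}.$$

By (i), there is $l$ with $g^{-l}\prec b_i^{\pm1}$ for all $i$. Hence $g^{k-2l}\prec g_i^k$, and therefore $g^{m(k-2l)}\prec g^{rk}$. For $k>2lm$ this yields $1\prec g^{k-2lm}\prec1$. $\diamond$

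We next give two ways of producing immaterial sets.

**Lemma 2.4.** *Let $F$ be a compactly supported Hamiltonian on $M$ whose support is $2$-displaceable. Let $Z$ be a compact invariant set of its flow $\varphi^t$, with $F>0$ on $Z$. Then $Z$ is immaterial in $M$.*

**Proof.** Let $b\in G(M)$ move $\operatorname{supp}F$ off itself. By (2), the path $b_t^{-1}\varphi^{kt}$ is positive on $Z$ for large $k$. Thus $b\prec_Z\varphi^k$, that is,
$$b\,(b^{-1}\varphi^{-k}b)\prec_Z1 .$$
The element in parentheses is supported off $Z$. Multiplying a path on the right by an isotopy supported off $Z$ does not change the motion of $Z$. Hence $b\prec_Z1$.

The same argument applies to $b^{-1}$ and gives $b^{-1}\prec_Z1$. So $1\prec_Zb\prec_Z1$. $\diamond$

For $\zeta,w\in\mathbb C$ we write $\zeta\times w=\operatorname{Im}(\bar\zeta w)$. The next lemma uses rotation about a contact submanifold; compare [PPP].

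**Lemma 2.5.** *Let $X$ be immaterial in $M$. Let $\Gamma\times\{|\zeta|<\delta\}$ be an open subset of $M$ on which $\xi=\ker(\alpha_\Gamma+\zeta\times d\zeta)$, where $\alpha_\Gamma$ is a contact form on $\Gamma$. Then $X\cup Z$ is immaterial for every compact $Z\subset\Gamma\times\{0\}$.*

**Proof.** Let $\mu$ be a contractible loop which is positive on an open set $N\supset X$. Choose a function $\rho\ge0$ with compact support in $\Gamma\smallsetminus X$ which is positive on $Z\smallsetminus N$.

For small $w\in\mathbb C$, let $\Psi_w$ be the time-one map of the Hamiltonian $2\rho(x)\chi(|\zeta|)\,\zeta\times w$. Here $\chi=1$ near $0$, and the support of $\chi$ is so small that $\Psi_w$ is supported off $X$. Where $\zeta\in\mathbb Rw$ and $\chi=1$, the contact vector field is $\rho(x)w$. Hence $\Psi_w(x,0)=(x,\rho(x)w)$.

The loop $\lambda_t=\Psi_\varepsilon^{-1}\Psi_{\varepsilon e^{2\pi it}}$ is contractible. At a point $(x,0)$, the function $h^\lambda_t$ is a positive multiple of $\rho(x)^2$. Thus $h^\lambda_t\ge0$ on $X\cup Z$, and it vanishes there only at points which are fixed by $\lambda$ and lie in $N$. By (1) and compactness, $\mu_t\lambda_{kt}$ is positive on $X\cup Z$ for every large integer $k$. $\diamond$

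Call a submanifold of dimension at most $n$ *nowhere Legendrian* if none of its tangent spaces is a Lagrangian subspace of $\xi$. In dimension less than $n$ this is automatic. In dimension $n$ it is generic, because the Legendrian planes have codimension $n(n+1)/2>n$ among all $n$-planes.

**Corollary 2.6.** *Let $X_0\subset\dots\subset X_k$ be compact subsets of $M$ such that each $X_i\smallsetminus X_{i-1}$ is a nowhere Legendrian submanifold of dimension at most $n$. If $X_0$ is empty or immaterial, then $X_k$ is immaterial.*

**Proof.** Let $T$ be a tangent space of such a submanifold. The space $T\cap\xi$ is not coisotropic, so its symplectic orthogonal contains a symplectic plane $P$. Then $T\subset P^\perp\oplus\mathbb Rv$ for some $v\notin\xi$. So the submanifold lies locally in a contact submanifold of codimension two. Locally, the latter has a neighborhood as in Lemma 2.5.

Suppose that $X_{i-1}$ is immaterial, and take an immaterial compact neighborhood of it. The part of $X_i$ outside the interior of this neighborhood is compact. It is therefore a finite union of sets $Z$ as in Lemma 2.5, which we add one at a time. $\diamond$

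## 3. Displacement in the complement of a loose Legendrian

A *formal Legendrian embedding* is a smooth embedding $f:S^n\to M$, or more generally an embedding of an $n$-manifold, together with a homotopy of bundle monomorphisms from $df$ to one with Legendrian image. Forgetting this homotopy is a Serre fibration over the space of smooth embeddings.

A connected Legendrian is *loose in* an open set $O$ if $O$ contains a *loose chart*. This is an open cell meeting the Legendrian in the standard zigzag disc of [Mu]; we shall not need its explicit form. A link is loose if each component is loose in the complement of the others.

We use the following h-principle of E. Murphy [Mu]. For (a) and (b), see also [CE, Section 7.7] and [EMu].

**Proposition 3.1.** *Let $S$ be a connected $n$-manifold without boundary, $n\geq2$. Assume that all embeddings $S\to M$ are proper and Legendrian outside a compact set, and that all families are constant outside a compact subset of $S$.*

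- (a) *Every formal Legendrian embedding is formally isotopic to a loose Legendrian embedding.*
- (b) *A formal isotopy between two loose Legendrian embeddings is homotopic, with fixed ends, to a Legendrian isotopy.*
- (c) *Let $S$ be closed. Suppose that a loop of Legendrian embeddings bounds a disc of formal Legendrian embeddings which all have the same loose chart $U$. That is, the preimage of $U$ is constant, and on it the family is constant and genuine. Then the loop is contractible among Legendrian embeddings.*

Legendrian isotopies extend to ambient contact isotopies supported near their traces, and this can be done in families.

**Lemma 3.2.** *Let $\Lambda\subset M$ be connected, properly embedded and loose. Let $B_1,\dots,B_k$ be disjoint adapted balls. Then some element of $G(M)$ carries $\Lambda$ to a Legendrian which is loose in each $\operatorname{int}B_i$ and differs from $\Lambda$ by a smooth isotopy compactly supported in $\bigcup\operatorname{int}B_i$.*

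**Proof.** Apply (a) in each $\operatorname{int}B_i$, and then (b) in $M$. $\diamond$

An *$n$-handlebody* in $M$ is a compact submanifold of codimension zero built from handles of index at most $n$. No condition is imposed on its contact structure. If $M$ is connected, so is the complement of an $n$-handlebody (see Section 5).

**Proposition 3.3.** *Let $M$ be connected and non-compact, and let $K\subset M$ be an $n$-handlebody. Let $\Lambda\subset M\smallsetminus K$ be a Legendrian sphere which is loose in $M\smallsetminus K$. If $K$ is $m$-displaceable in $M$, then it is $m$-displaceable in $M\smallsetminus\Lambda$.*

**Proof.** Let $b_{i,t}$ be compactly supported contact isotopies such that the sets $K_i=b_{i,1}(K)$, $i=1,\dots,m$, are pairwise disjoint.

**Step 1: fixed charts.** The conclusion is unchanged if we move $\Lambda$ by an element of $G(M\smallsetminus K)$. Since $M$ is non-compact, some non-empty open set avoids $K$ and the supports of all the $b_{i,t}$. Move a point of $\Lambda$ into this set and apply Lemma 3.2 in $M\smallsetminus K$. We obtain two disjoint balls $B,B'$ in this set, each containing a loose chart of $\Lambda$.

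Let $\iota:S^n\to M$ parametrize $\Lambda$. Let $\mathcal S$ be the space of smooth embeddings which agree with $\iota$ near the disc $\iota^{-1}(B)$ and send its complement to $M\smallsetminus B$. Let $\mathcal F$ be the corresponding space of formal Legendrian embeddings, genuine near that disc. The paths $\beta_i(t)=b_{i,t}\,\iota$ are Legendrian paths in $\mathcal F$.

**Step 2: a common position for $\Lambda$.** By Proposition 5.2, there is a path $r$ in $\mathcal S$ from $\iota$ to an embedding $\iota_1$ avoiding all the $K_i$, with the following property.

> $(*)$ For every $i$, the concatenation $\beta_i^{-1}*r$ is homotopic, with fixed ends, to a path $q_i$ of embeddings avoiding $K_i$.

Lift $r$, and then these homotopies, to $\mathcal F$. Apply (a) in $M\smallsetminus(B\cup K_1\cup\dots\cup K_m)$, and append the resulting formal isotopy to $r$ and to each $q_i$. Now $(*)$ holds in $\mathcal F$, and $\iota_1$ is Legendrian and loose in that open set.

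Both ends of $q_i$ are loose in $M\smallsetminus(B\cup K_i)$; for the initial end this is ensured by $B'$. By (b), applied in that manifold, we may take $q_i$ Legendrian. By (b) in $M\smallsetminus B$, we may take $r$ Legendrian as well.

The Legendrian loop $\beta_i*q_i*r^{-1}$ is contractible in $\mathcal F$, and the loose chart in $B$ is fixed during the contraction. By (c), this loop is contractible among Legendrian embeddings in $M$.

**Step 3: ambient isotopies.** Let $u_t$ be a contact isotopy extending $r$. The path $b_{i,1}^{-1}q_i$ starts at $\iota$ and avoids $K$. Extend it to a contact isotopy $v_{i,t}$ supported off $K$, and put
$$w_{i,t}=u_t^{-1}\,b_{i,t}\,v_{i,t}.$$
The sets $w_{i,1}(K)=u_1^{-1}(K_i)$ are pairwise disjoint.

By Step 2, $w_{i,t}\,\iota$ is a contractible loop of Legendrian embeddings. Lift its contraction by isotopy extension. This joins the identity to $w_{i,1}$ through contactomorphisms fixing $\Lambda$ pointwise. The trace of $K$ under this new isotopy is a compact subset of $M\smallsetminus\Lambda$. Cutting off the Hamiltonian outside a neighborhood of the trace gives an element of $G(M\smallsetminus\Lambda)$ which carries $K$ to $w_{i,1}(K)$. $\diamond$

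**Proposition 3.4.** *Let $O$ be a connected non-compact contact manifold. Let $B^+\subset O$ be a ball adapted to a Legendrian sphere. Let $\Lambda$ be a Legendrian sphere obtained from that one by a smooth isotopy compactly supported in $\operatorname{int}B^+$. If $\Lambda$ is loose in $O\smallsetminus B^+$, then every compact set $C\subset\operatorname{int}B^+\smallsetminus\Lambda$ is immaterial in $O\smallsetminus\Lambda$.*

**Proof.** We may assume $C\ne\varnothing$. Identify $B^+$ with a cap in $S^{2n+1}$. Complete $\Lambda\cap B^+$ to a sphere $T\subset S^{2n+1}$ by adding the rest of the real sphere. Thus $\infty\in T$.

Lemma 5.3 provides the following objects:

- an open set $D\ni\infty$ disjoint from $C$;
- a positive Hamiltonian on $S^{2n+1}$ whose flow preserves $D$;
- a smooth isotopy, supported off $C\cup\{\infty\}$, which carries $T$ into $D$.

Cut off the Hamiltonian of $\mathcal E^t$ outside a small neighborhood of $S^{2n+1}\smallsetminus\operatorname{int}B^+$. The resulting flow is supported off $C$. It preserves $T$, because its Hamiltonian vanishes on $T$. Conjugate the three objects by a large time of this flow. We may then assume that $D$ contains $S^{2n+1}\smallsetminus\operatorname{int}B^+$ and that the smooth isotopy is supported in $\operatorname{int}B^+\smallsetminus C$.

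This isotopy lifts to a formal Legendrian isotopy of $\Lambda$ in $O\smallsetminus C$. Apply (a) to its end inside $D\cap\operatorname{int}B^+$. We obtain a Legendrian sphere $\Lambda_1$ which agrees with $\Lambda$ outside $B^+$ and satisfies $\Lambda_1\cap B^+\subset D$. By (b), an element of $G(O\smallsetminus C)$ carries $\Lambda$ to $\Lambda_1$. So it suffices to prove that $C$ is immaterial in $O\smallsetminus\Lambda_1$.

The compact set $Z=S^{2n+1}\smallsetminus D$ contains $C$ and lies in $\operatorname{int}B^+\smallsetminus\Lambda_1$. This open set is diffeomorphic to $\mathbb R^{2n+1}\smallsetminus\mathbb R^n$, because all our changes of $\Lambda$ were smooth isotopies inside $B^+$. Hence it contains an $n$-handlebody $K\cong S^n\times D^{n+1}$ with $Z\subset\operatorname{int}K$.

Since $K$ lies in the interior of a ball, it is $2$-displaceable in $O$. By Proposition 3.3, it is $2$-displaceable in $O\smallsetminus\Lambda_1$. Cut off the positive Hamiltonian so that it is unchanged near $Z$ and supported in $K$. Its flow still preserves $Z$, and Lemma 2.4 applies. $\diamond$

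## 4. Proof of the non-orderability theorems

We quote two facts about open books.

**Proposition 4.1.**

1. *Let $L,L_+$ be the skeleta of two distinct Weinstein pages of an open book supporting $Y_0$. There is a contact flow which preserves $L$ and carries each compact subset of $Y_0\smallsetminus L$ into any given neighborhood of $L_+$.*
2. *The boundary of a subcritical Weinstein domain of dimension at least six is supported by an open book whose Weinstein page has a loose skeleton.*

Item 1 is [CM, Proposition 3.5]; see also [HS]. Item 2 is established in the proof of [HS, Theorem 1.5]. There the domain is written as $V\times\mathbb C$ by [CE, Theorem 14.16], and the looseness of the cells of the page $V$ is deduced from [CMP].

The Reeb field of a supporting form is transverse to the pages. So, for each $m$, its flow gives $m$ disjoint images of a small neighborhood of $L_+$ without meeting $L$. Together with item 1, after cutting off Hamiltonians, this shows that
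$$\text{every compact subset of }Y_0\smallsetminus L\text{ is infinitely displaceable in }Y_0\smallsetminus L. \tag{3}$$

Now let $Y_0$, its loose skeleton $L$ and the loose link $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_k$ be as in Theorem 2. We may move $L$ and $\Lambda$ *independently* by contact isotopies of $Y_0$, since this affects neither (3) nor the contact manifold $Y$.

By general position, assume $L\cap\Lambda=\varnothing$. Choose pairwise disjoint open neighborhoods $\Omega\supset L$ and $O_j\supset\Lambda_j$, with $O_j$ tubular. In $O_j$ choose balls adapted to $\Lambda_j$: two concentric ones $B_j\subset\operatorname{int}B_j^+$, and a third one $B'_j$ disjoint from $B_j^+$.

Apply Lemma 3.2 to each $\Lambda_j$ in the complement of the other components, with the balls $B_j,B_j'$. Apply it also to each $n$-cell of $L$ in the complement of the rest of $L$, with a small ball in $\Omega$. After this:

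- $\Lambda_j\subset O_j$ is loose in $\operatorname{int}B_j$ and in $\operatorname{int}B'_j$;
- the triple $(O_j,B_j^+,\Lambda_j)$ satisfies the hypotheses of Proposition 3.4;
- $L\subset\Omega$, and each $n$-cell $e$ is loose in $\Omega\smallsetminus(L\smallsetminus e)$.

### 4.1 The skeleton

**Lemma 4.2.** *After a contact isotopy supported in $\Omega$, the complex $L$ is immaterial in $\Omega$.*

**Proof.** By Corollary 2.6, $L^{n-1}$ is immaterial in $\Omega$. We add the $n$-cells one by one. Let $X$ be the union of $L^{n-1}$ and the cells already treated. Let $N$ be an immaterial compact neighborhood of $X$, and let $e$ be the next cell.

The set $e\smallsetminus\operatorname{int}N$ is compact. A small smooth isotopy, compactly supported in $\Omega\smallsetminus(L\smallsetminus e)$, carries $e$ to a submanifold $e^\flat$ which is nowhere Legendrian outside $N$. By Corollary 2.6, the compact set $N\cup e^\flat$ is immaterial. Let $N'$ be an open neighborhood of it whose closure is immaterial.

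The isotopy makes $e^\flat$ a formal Legendrian. By (a), applied in $N'\smallsetminus(L\smallsetminus e)$, it is formally isotopic to a loose Legendrian $e'\subset N'$. By (b), a contact isotopy supported in $\Omega\smallsetminus(L\smallsetminus e)$ carries $e$ to $e'$. The compact set $X\cup e'\subset N'$ is immaterial. The other cells remain loose, since the isotopy is ambient. $\diamond$

### 4.2 The belt spheres

Let $\Lambda_j^\vee\subset Y$ be the belt sphere of the $j$-th surgery. We identify $Y\smallsetminus\bigcup\Lambda_j^\vee$ with $Y_0\smallsetminus\Lambda$ by the standard model, which we now recall.

On $\mathbb R^{n+1}_q\times\mathbb R^{n+1}_p$ take the Liouville form $2p\,dq+q\,dp$. For small $\delta$, neighborhoods of $\Lambda_j$ and $\Lambda_j^\vee$ are
$$U=\{|q|=1,\ |p|<\delta^2\},\qquad U^\vee=\{|p|=1,\ |q|<\delta\}.$$
The Liouville flow glues $U\smallsetminus\Lambda_j$ to $U^\vee\smallsetminus\Lambda_j^\vee$ by $(q,p)\mapsto(|p|^{1/2}q,\ p/|p|)$. This map preserves the direction of $q$.

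Fix a unit vector $e_0$. Reparametrize $\Lambda_j$ by a diffeomorphism isotopic to the identity, and then take $\delta$ small. In this way we arrange that $U\subset O_j$ and
$$B_j\cap U\subset\{\angle(q,e_0)<\tfrac{\pi}{12}\},\qquad U\cap\{\angle(q,e_0)\le\tfrac\pi2\}\subset\operatorname{int}B_j^+ . \tag{4}$$
Put
$$O_j^\vee=(O_j\smallsetminus\Lambda_j)\cup\Lambda_j^\vee,\qquad X_j=(B_j\smallsetminus\Lambda_j)\cup\Lambda_j^\vee .$$
The first set is open in $Y$ and the second is compact.

**Lemma 4.3.** *The set $X_j$ is immaterial in $O_j^\vee$.*

**Proof.** On $U^\vee$ set $q'=q+(p\cdot q)p$. Then $2p\,dq+q\,dp=p\,dq'$. So $(q',p)$ are coordinates on the unit cotangent bundle of $\mathbb R^{n+1}$, and $\Lambda_j^\vee$ is the fibre over $0$.

The vector $q'$ is obtained from $q$ by doubling one orthogonal component. Hence $|q'|\ge|q|$ and $\angle(q,q')\le\arcsin\frac13<\frac\pi6$. Let $Q$ be the closed convex cone $\{\angle(q',e_0)\le\frac\pi4\}$, including its apex. By (4), the set $X_j\cap U^\vee$ lies over $Q$. Again by (4), every point lying over $Q\cap\{0<|q'|<\delta\}$ belongs to $\operatorname{int}B_j^+\smallsetminus\Lambda_j$.

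Take a function $\chi\ge0$ compactly supported in $\{|q'|<\delta\}$, with $\chi(0)>0$. The time-one map of the field $\chi e_0$ sends $Q$ into $Q\smallsetminus\{0\}$. Its cotangent lift is an element $\theta\in G(O_j^\vee)$, and $\theta(X_j)$ is a compact subset of $\operatorname{int}B_j^+\smallsetminus\Lambda_j$.

By Proposition 3.4, $\theta(X_j)$ is immaterial in $O_j\smallsetminus\Lambda_j\subset O_j^\vee$. Conjugating by $\theta$ gives the result. $\diamond$

### 4.3 The attractor and the repeller

**Proof of Theorem 2.** The loops of Lemmas 4.2 and 4.3 have disjoint supports. Their product shows that
$$X=L\cup X_1\cup\dots\cup X_k$$
is immaterial in $Y$. Let $N$ be an immaterial compact neighborhood of $X$ with smooth boundary.

On $Y\smallsetminus\operatorname{int}N$ choose a self-indexing Morse function $f$ whose maximal level is the regular level $\partial N$. Multiply $-\nabla f$ by a smooth non-negative function vanishing exactly on $N$. This gives a flow $\psi^t$ on $Y$ which fixes $N$. We define its attractor and repeller by
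$$A=\bigcup_{\operatorname{ind}x\le n}W^u_x,\qquad R=N\cup\bigcup_{\operatorname{ind}x\ge n+1}W^s_x ,$$
where $x$ runs over the critical points of $f$.

The stable manifolds occurring in $R$ have dimension at most $n$. After moving $N$, $f$ and $\psi^t$ by a generic diffeomorphism close to the identity, they are nowhere Legendrian, and $N$ is still an immaterial neighborhood of $X$.

For each $i\ge n+1$, the union of $N$ with the stable manifolds of the points of index at least $i$ is compact. Indeed, its complement consists of the points whose orbits enter the open set $\{f<i-\frac12\}$. Corollary 2.6, applied to this filtration, shows that $R$ is immaterial.

Let $C\subset Y\smallsetminus R$ be compact. It lies in the basin of $A$, so for large $t$ it is contained in the $n$-handlebody
$$K=\psi^{-t}\bigl(\{f\le n+\tfrac12\}\bigr).$$
Since $K$ avoids $X$, we may regard it as a subset of $Y_0\smallsetminus(L\cup\Lambda\cup B_1\cup\dots\cup B_k)$.

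Put $M_0=Y_0\smallsetminus L$ and $M_j=M_{j-1}\smallsetminus\Lambda_j$. These manifolds are connected and non-compact. By (3), $K$ is infinitely displaceable in $M_0$. The chart in $B_j$ makes $\Lambda_j$ loose in $M_{j-1}\smallsetminus K$. Applying Proposition 3.3 for $j=1,\dots,k$, we find that $K$ is infinitely displaceable in $M_k$, which is an open subset of $Y$.

Thus $R$ satisfies the hypotheses of Proposition 2.3, and $Y$ is non-orderable. $\diamond$

**Proof of Theorem 1.** We may assume that the domain is connected. By Definition 1.2 and Gray's theorem, its boundary is obtained from the boundary of a subcritical domain by surgery along a loose link. By item 2 of Proposition 4.1, Theorem 2 applies. $\diamond$

## 5. Topological background

Let $K\subset M$ be an $n$-handlebody. Take a self-indexing Morse function on $K$ with indices at most $n$ and maximal on $\partial K$. The attractor $\Sigma$ of its descending gradient flow is the *spine* of $K$. It is compact and is a finite union of submanifolds of dimension at most $n$. Those of dimension $n$ are open in $\Sigma$.

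The reversed flow, cut off just outside $K$, has the following property.

> (P) Any compact set disjoint from $\Sigma$ can be moved off $K$ by an isotopy which preserves $\Sigma$ and is supported in a prescribed neighborhood of $K$.

In particular, $M\smallsetminus K$ is connected if $M$ is.

Let $\iota$, $B$ and $\mathcal S$ be as in the proof of Proposition 3.3. Let $K_1,\dots,K_m\subset M\smallsetminus B$ be disjoint $n$-handlebodies with spines $\Sigma_1,\dots,\Sigma_m$. The following lemma adapts the removal of crossings in [BIP] and [Ts].

**Lemma 5.1.** *Fix $i$. Let $\lambda$ be a path in $\mathcal S$ whose start avoids $\Sigma_i$ and whose end avoids all the spines. There is a path $\lambda'$ in $\mathcal S$, starting at the end of $\lambda$, such that:*

1. *$\lambda'$ avoids $\Sigma_j$ for $j\ne i$, and its end avoids all the spines;*
2. *$\lambda*\lambda'$ is homotopic in $\mathcal S$, with fixed ends, to a path avoiding $\Sigma_i$.*

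**Proof.** The conditions on the ends of $\lambda$ are open, so we may perturb $\lambda$ together with its ends. Put the map $F(t,x)=\lambda_t(x)$ in general position, outside a small closed neighborhood of $\iota^{-1}(B)$ on which it is constant in $t$.

Then $F^{-1}(\Sigma_i)$ consists of finitely many points $(t_l,x_l)$, with $0<t_l<1$ and the $x_l$ distinct. In the perturbed region, the double points of $F$ form a set of dimension at most one. The singular points and the preimages of the other spines form sets of dimension zero. The projections of all these sets to $S^n$ have dimension at most $1<n$, so in general position they miss the points $x_l$.

Hence there are small disjoint discs $d_l\ni x_l$ such that $F$ embeds each $[0,1]\times d_l$. Moreover, the image of $[0,1]\times d_l$ meets neither the other spines nor the image of the rest of $[0,1]\times S^n$.

Consider the convex set of smooth functions $\sigma:S^n\to[0,1]$ which are constant outside $\bigcup d_l$. For each of them, the map $F_\sigma(x)=F(\sigma(x),x)$ belongs to $\mathcal S$. The path $\lambda$ corresponds to the segment from $0$ to $1$.

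Choose such a function $\tau$, equal to $1$ outside $\bigcup d_l$ and to $0$ at each $x_l$. Let $\lambda'$ correspond to the segment from $1$ to $\tau$. It differs from $\lambda_1$ only inside the sets $F([0,1]\times d_l)$, so it avoids the other spines. By convexity, $\lambda*\lambda'$ is homotopic to the path $F_{s\tau}$, $s\in[0,1]$. This path avoids $\Sigma_i$, since $s\tau(x_l)=0\ne t_l$. $\diamond$

**Proposition 5.2.** *For each $i$, let $\beta_i$ be a path in $\mathcal S$ from $\iota$ to an embedding avoiding $K_i$. There is a path $r$ in $\mathcal S$ from $\iota$ to an embedding avoiding all the $K_i$, such that each $\beta_i^{-1}*r$ is homotopic in $\mathcal S$, with fixed ends, to a path avoiding $K_i$.*

**Proof.** We first obtain the statement with $\Sigma_i$ in place of $K_i$. Start with a short path $r$ whose end avoids all the spines. For $i=1,\dots,m$ in turn, apply Lemma 5.1 to $\beta_i^{-1}*r$ and replace $r$ by $r*\lambda'$. The properties obtained for earlier indices persist, because $\lambda'$ avoids the other spines.

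Next, use (P) in disjoint neighborhoods of the $K_i$ which avoid $B$. This prolongs $r$ by a path avoiding all the spines and ending outside all the $K_i$.

Now $\beta_i^{-1}*r$ is homotopic to a path which avoids $\Sigma_i$ and has both ends outside $K_i$. Apply (P) to the trace of this path, in a neighborhood of $K_i$ disjoint from $B$ and from the two ends. $\diamond$

The last lemma uses two classical results.

- **Gromov's theorem** [EM, Section 7.2]. On an open manifold, every formal solution of an open, diffeomorphism-invariant differential relation is homotopic to a genuine solution.
- **Haefliger's theorem** [Ha]. For $n\ge2$, homotopic embeddings of $S^n$ in a simply connected $(2n+1)$-manifold are isotopic.

**Lemma 5.3.** *Let $T\subset S^{2n+1}$ be a smoothly embedded $n$-sphere containing $\infty$. Let $C$ be a non-empty compact set disjoint from $T$. There are an open set $D\ni\infty$ disjoint from $C$, a positive contact Hamiltonian on $S^{2n+1}$ whose flow preserves $D$, and a smooth isotopy supported off $C\cup\{\infty\}$ which carries $T$ into $D$.*

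**Proof.** Let $E$ be an open tubular neighborhood of $T$ disjoint from $C$. It is simply connected. The symplectic bundle $\xi|_E$ is trivial, because $E$ misses a point of the sphere.

The manifold $\Gamma=S^n\times\mathbb R^{n-1}$ is open and parallelizable. For maps $\phi:\Gamma\to E$, the condition that $\phi^*\alpha$ be a contact form is open and diffeomorphism-invariant. It has a formal solution over the projection $\Gamma\to S^n\cong T$, namely
$$T\Gamma\cong\mathbb R\oplus\mathbb C^{n-1}\subset\mathbb R\oplus\mathbb C^n .$$
By Gromov's theorem, this projection is homotopic to a contact immersion with trivial symplectic normal bundle. After a small perturbation, the immersion embeds $S^n\times\{0\}$. It therefore embeds a compact tubular neighborhood $\Gamma_0$ of this sphere.

A neighborhood of $\Gamma_0$ in $E$ has the normal form $\alpha_\Gamma+\zeta\times d\zeta$. For small $\varepsilon$, put
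$$D=\operatorname{int}\Gamma_0\times\{\varepsilon<|\zeta|<2\varepsilon\}.$$
This set is connected and invariant under rotation of $\zeta$. The Hamiltonian of the rotation is $|\zeta|^2$, which is positive near the closure of $D$. Extend it from there to a positive Hamiltonian on $S^{2n+1}$. After conjugating by a contact isotopy supported in $E$, we have $\infty\in D$.

The set $D$ contains an embedded sphere homotopic to $T$ in $E$. By Haefliger's theorem, some isotopy $\eta_t$ compactly supported in $E$ carries $T$ into $D$.

Follow $\eta_t$ by an isotopy supported in $D$, so that $\eta_1$ becomes the identity near $\infty$. The motion of a frame at $\infty$ is then a loop in the oriented frame bundle of $E$. Since $E$ is simply connected, the fundamental group of this bundle is generated by a full rotation. Adding such a rotation inside $D$ if necessary, we make the loop contractible. By isotopy extension, $\eta_1$ is then joined to the identity through diffeomorphisms supported in $E\smallsetminus\{\infty\}$. $\diamond$
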